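\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}

\title{Derived localization for quantum groups at roots of unity\\ by reduction to rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
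\maketitle

\begin{abstract}
We give a short proof of the derived localization theorem of Backelin and Kremnizer. It covers every regular parameter and every root of unity of odd order (prime to $3$ in type $G_2$). It uses no Azumaya algebras, no reduction modulo $p$ and no Serre duality. The cohomology of the sheaf of differential operators is computed by letting Demazure operators act on Hochschild homology. Generation follows from a rank-one eigenvalue computation.
\end{abstract}

\section{Introduction}

Let $\mathfrak g$ be a complex semisimple Lie algebra with weight lattice $\Lambda$ and Weyl group $W$. Let $q$ be a root of unity of odd order $\ell>1$, with $3\nmid\ell$ if $\mathfrak g$ has a factor $G_2$. Let $U$ be the simply connected De Concini--Kac quantum group, $U^{fin}$ its ad-finite part, and $\cO$ the quantized function algebra. A \emph{$G$-module} is an $\cO$-comodule, and a \emph{$B$-module} is a comodule over the Borel quotient of $\cO$.

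Fix a character $\lambda$ of $U^0=\C[K_\mu:\mu\in\Lambda]$ and extend it to $U(\mathfrak b)$. Let $\cA_\lambda$ be the category $\cD^\lambda_{B_q}(G_q)$ of \cite{BK}. Its objects are modules $M$ over the smash product $\cD=\cO\#U$, with a $B$-action $\beta$, such that $\cD\ot M\to M$ is equivariant and $xm=\lambda(x_2)\beta(x_1)m$ for $x\in U(\mathfrak b)$. The functor $\Gamma(M)=M^B$ is represented by $\cD^\lambda=\cO\ot M_\lambda$, where $M_\lambda$ is the Verma module with its adjoint $B$-action.

Let $U^\lambda$ be the reduction of $U^{fin}$ at the Harish-Chandra character of $M_\lambda$. Define $t_\lambda\in T=\Hom(\Lambda,\C^\times)$ by
\[
t_\lambda(\eta)=\lambda(K_{2\eta})\,q^{(2\rho,\eta)}.
\]
Call $t\in T$ \emph{regular} if $t(\alpha)\neq1$ for all roots $\alpha$. Call $\lambda$ regular if $t_\lambda$ is.

\begin{theorem}\label{A}
For every $\lambda$, the natural map $U^\lambda\to\Gamma(\cD^\lambda)=\End(\cD^\lambda)$ is an isomorphism, and $R^{>0}\Gamma(\cD^\lambda)=0$. If $\lambda$ is regular, then
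\[
R\Gamma:D^b(\cA_\lambda)\longrightarrow D^b(U^\lambda\text{-}\mathrm{mod})
\]
is an equivalence.
\end{theorem}

This is the main theorem of \cite[\S3.5]{BK}. Three points of reading should be noted.
\begin{itemize}
\item Regularity is assumed in the statements from which \cite{BK} deduces the theorem. It cannot be dropped: for $\lambda=q^{-\rho}$ the category $\cA_\lambda$ contains an acyclic line bundle.
\item The ideal defining $U^\lambda$ is generated by central elements, as in \cite{BK2}. At a root of unity the full annihilator of $M_\lambda$ is larger.
\item $\Gamma$ naturally produces right modules. The anti-automorphism $E_i\mapsto F_iK_i$, $F_i\mapsto K_i^{-1}E_i$, $K_\mu\mapsto K_\mu$ preserves $U^{fin}$ and fixes the Harish-Chandra centre, so the side is immaterial.
\end{itemize}

\paragraph{Previous results.}
The proof in \cite{BK} follows Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}. It realizes $\cD^\lambda$ as a generically Azumaya algebra on a twisted cotangent bundle. It then computes $R\Gamma(\cD^\lambda)$ by reduction to characteristic $\ell$, for $\ell$ a prime above the Coxeter number, and ends with a Calabi--Yau argument. Tanisaki pointed out a gap in the computation of $R\Gamma(\cD^\lambda)$ \cite[\S1.5]{T3}.

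The preprint \cite{BK2} offers another computation, through the Frobenius centre. Its vanishing step filters $M_\lambda\ot V$ by the modules $M_{\lambda+\mu}$. As $B$-modules, however, the subquotients are $M_{\lambda+\mu}\ot\C_\mu$, which the vanishing quoted there does not cover.

The best complete proof I know is Tanisaki's, for a variant with $U$ in place of $U^{fin}$. It occupies three papers. The Azumaya property is proved in \cite{T1}. In \cite{T2} the equivalence is reduced to the conjecture
\begin{equation}\label{conj}
R\Ind_B^G\cO(B)_{\ad}\cong\cO_{\ad}\ot_{\C[T]^W}\C[T].
\end{equation}
In \cite{T3} a weak form of \eqref{conj} is derived from the case $q=1$ using canonical bases. This gives the equivalence when $\ell$ is a prime power and the $\ell$-th power of the parameter has finite order prime to $\ell$. Type $A$ is known without the prime power assumption, and the general case is stated as a conjecture in the introduction to \cite{T4}.

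\paragraph{What is new.}
We prove Theorem~\ref{A} from the standard facts (S1)--(S5) below, using no result of \cite{BK,BK2,BMR,T1,T2,T3}. There are two steps.
\begin{enumerate}
\item \emph{Cohomology} (Theorem~\ref{B}, which contains \eqref{conj}). The left side of \eqref{conj} is computed by Hochschild homology of the category of $B$-modules. Demazure functors therefore act on it. Together with $\C[T]$ they generate a matrix algebra over $\C[T]^W$, and \eqref{conj} is Morita equivalence.
\item \emph{Generation} (Theorem~\ref{C}). The rank-one case of the first step identifies the parameters $t$ and $s_it$. This symmetry shows that the extremal Verma subquotients of $V\ot M_\lambda$ split off modulo the others.
\end{enumerate}
The Frobenius centre, the geometry of the Springer resolution and finiteness of global dimension play no role.

Several ingredients are borrowed. The Morita argument is modelled on one in equivariant $K$-theory \cite{HLS}. The link between adjoint quotients and Hochschild homology is well known \cite{BFN}, as is additivity \cite{Ke}. The functors $T_i$ of \S5 are a form of the intertwining functors of \cite{BB}, whose quantization is suggested in \cite{BK2}. Filtering by the length of weights follows \cite{vdK,Be,SvdK}.

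\section{Standard facts}

We use the conventions of \cite{Ja}, so $\Delta E_i=E_i\ot1+K_i\ot E_i$. Fix a root $q^{1/m}$ with $m(\Lambda,\Lambda)\subset\mathbb Z$, and let $\mathbb A$ be the local ring of $\C[v^{\pm1/m}]$ at this value. The algebras $U$, $\cO$ and Lusztig's divided power algebra $\dot U$ are specializations of free $\mathbb A$-forms. As in \cite{BK}, $U^{fin}$ is the specialization of the ad-finite part of $U_{\mathbb A}$.

Let $P$ be a standard parabolic, $B\subset P\subset G$. The minimal ones are denoted $P_i$. Write $\Rep P$ for the integrable $\Lambda$-graded modules over the corresponding subalgebra of $\dot U$, that is, the $\cO(P)$-comodules. Write $\rep P$ for the finite-dimensional ones. The roots of $B$ are positive. Let $W_P$ be the Weyl group of $P$, with longest element $w_P$. Put
\[
R=\C[T]=\bigoplus_{\eta\in\Lambda}\C e^\eta,\qquad R_P=R^{W_P},\qquad
\partial_if=\frac{f-e^{\alpha_i}s_if}{1-e^{\alpha_i}}.
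\]

\begin{description}
\item[(S1)] \cite{St}, \cite{HLS}. The $\partial_i$ are idempotents satisfying the braid relations, so they define operators $\partial_w$ for $w\in W$. The ring $R$ is free over $R^W$, and the $\partial_w$ form an $R$-basis of $\End_{R^W}(R)$.

\item[(S2)] \cite{APW,AW,RH,Wo}. Induction $\Ind^P:\Rep B\to\Rep P$ satisfies the tensor identity on both sides. Its derived functors preserve finite-dimensionality and vanish above $N$, the number of positive roots.

If $\eta$ is antidominant for $W_P$, then $R\Ind^P\C_\eta$ lies in degree $0$, maps onto $\C_\eta$, and has the Weyl character $\partial_{w_P}e^\eta$ (Kempf vanishing).

If $n=\langle\eta,\alpha_i^\vee\rangle>0$, then $R\Ind^{P_i}\C_\eta$ lies in degree $1$ and has character $\sum_{0<k<n}e^{\eta-k\alpha_i}$.

\item[(S3)] \cite{APW2,Lu}. The Steinberg module $St$ is projective in $\Rep G$. Frobenius pullback is an exact monoidal functor from representations of the classical adjoint Borel group to $\Rep B$. It multiplies weights by $\ell$ and takes representations of the classical adjoint group to $G$-modules.

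\item[(S4)] \cite[Ch.~7, 8]{Ja}. Let $\Theta=\sum_{\gamma\ge0}\Theta_\gamma$ be the quasi-$R$-matrix, with $\Theta_0=1\ot1$. Over $\mathbb A$ we have $\Theta_\gamma=\sum_by_b\ot x_b$ for bases $y_b$ of $U^-_{-\gamma}$ and $x_b$ of $\dot U^+_\gamma$. Also $\Theta_\gamma\in\dot U^-\ot U^+$. The formula
\begin{equation}\label{braid}
c_{Z,M}(z\ot m)=\Theta(K_{-\wt z}\,m\ot z)
\end{equation}
defines a braiding. Its linearity and the hexagon axioms come from identities among the $\Theta_\gamma$ in the generic quantum group. The same holds for Levi subalgebras.

\item[(S5)] \cite{JL,DK}. The ad-finite part of the \emph{generic} quantum group is $\bigoplus_{\mu\text{ dominant}}\ad(U)K_{-2\mu}$. The Harish-Chandra centre of $U$ consists of ad-invariant elements $z_f$, $f\in R^W$, where $z_f$ acts on each $M_\lambda$ by $f(t_\lambda)$.
\end{description}

We note two consequences. Applying Kempf vanishing to the weights of $Z\ot\C_{-\mu}$ gives:
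\begin{equation}\label{ample}
\text{for $Z\in\rep B$ and $\mu\gg0$, $Z$ is a quotient of $V\ot\C_\mu$ for some $V\in\rep G$.}
\end{equation}
Dually, $Z$ embeds in some $V\ot\C_{-\mu}$. Next, the injective hull of $\C_\xi$ has weights $\le\xi$, so
\begin{equation}\label{ext}
\Ext^\bullet_B(\C_\nu,\C_\xi)\ne0\ \Longrightarrow\ \nu\le\xi.
\end{equation}
If $\nu<\xi$, then $|\nu|<|\xi|$ when $\nu$ is dominant, and $|\nu|>|\xi|$ when $\xi$ is antidominant.

Let $D_P=\mathrm{Res}\circ R\Ind^P$, an endofunctor of $D^b(\rep B)$, and let $D_i=D_{P_i}$. By (S2) and transitivity, $D_iD_P\cong D_P\cong D_PD_i$ when $P_i\subset P$. The next lemma is known (cf.\ \cite{APW,RH}). We include a proof.

\begin{lemma}\label{BS}
If $w_P=s_{i_1}\cdots s_{i_n}$ is reduced, the counits give isomorphisms
\[
D_P\longleftarrow D_{i_1}\cdots D_{i_n}D_P\longrightarrow D_{i_1}\cdots D_{i_n}.
\]
\end{lemma}

\begin{proof}
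Only the second map needs proof. Let $\mathcal B_{<d}$ be the triangulated subcategory generated by the $\C_\nu$ with $|\nu|<d$. Every $D_P$ preserves it, by induction on $|\nu|$: either Kempf vanishing applies to $\nu$, or $D_P\C_\nu=D_PD_i\C_\nu$ with $D_i\C_\nu\in\mathcal B_{<|\nu|}$. Every $D_P$ also preserves the right orthogonal $\mathcal B_{<d}^\perp$, since
\[
R\Hom_B(Y,D_PZ)=R\Hom_P((D_PY^*)^*,D_PZ)=R\Hom_B((D_PY^*)^*,Z).
\]

Let $\eta$ be antidominant and $d=|\eta|$. Put $K=\ker(D_P\C_\eta\to\C_\eta)$ and $C=D_{i_1}\cdots D_{i_n}K$. By \eqref{ext}, $\C_\eta$ lies in $\mathcal B_{<d}^\perp$, and hence so does $C$.

By (S2), each $D_i$ preserves the property that all weights have length $\le d$ and those of length $d$ occur only in $H^0$. So $C$ has this property. Its Euler character is $\partial_{w_P}(\partial_{w_P}e^\eta-e^\eta)=0$. Hence $C\in\mathcal B_{<d}$, and so $C=0$.

Thus the cone $\Psi(Z)$ of the second map vanishes for $Z=V\ot\C_\eta$. Any module $Z$ embeds in such a module, so $\Psi(Z)\cong\Psi(Z')[-1]$ for another module $Z'$. Since $\Psi$ of a module lies in degrees $\ge-1$, iteration gives $\Psi=0$.
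\end{proof}

\section{The modules $[Y]$}

For $Z\in\rep P$ we use the evaluation $Z^*\ot Z\to\C$ and the coevaluation $\C\to Z^*\ot Z$, $1\mapsto\sum z_k^*\ot K_{2\rho}z_k$. Both are $P$-maps. For $Y\in\Rep P$ define the $P$-module
\[
[Y]_P=\int^{Z\in\rep P}Z^*\ot Y\ot Z.
\]
This coend is the direct sum over $Z$, modulo the relations $f^*\xi\ot y\ot z=\xi\ot y\ot fz$ for morphisms $f$. As a vector space it is $\cO(P)\ot Y$, and $[\C]_P=\cO(P)_{\ad}$.

Let $\cY_P$ be the category of $M\in\Rep P$ equipped with $P$-maps $a_Z:Z^*\ot M\ot Z\to M$ that respect these relations and satisfy
\[
a_\C=1,\qquad a_{Z\ot Z'}=a_{Z'}(1\ot a_Z\ot1).
\]
These are the anti-Yetter--Drinfeld modules of \cite{HKRS}. They are the modules over the exact monad $[-]_P$. So $\cY_P$ is a Grothendieck category, and $[-]_P$ is left adjoint to the forgetful functor.

A $P$-map $\phi:Z\ot X\to Y\ot Z$ gives $X\to Z^*\ot Y\ot Z$ by coevaluation, hence a morphism
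\[
\langle Z,\phi\rangle:[X]_P\to[Y]_P.
\]
It behaves like a trace. Suppose $\phi(Z'\ot X)\subset Y\ot Z'$ for a submodule $Z'$, and let $\phi',\phi''$ be the induced maps. A basis adapted to $Z'$ shows that
\begin{equation}\label{trace}
\langle Z,\phi\rangle=\langle Z',\phi'\rangle+\langle Z/Z',\phi''\rangle.
\end{equation}

\paragraph{The action of $R_P$.}
Let $L\in\rep P$ be inflated from the Levi factor. Then \eqref{braid} defines $c_{L,M}$ for all $M\in\Rep P$, as only the Levi part of $\Theta$ contributes. It is a $P$-map. Indeed, it is the braiding of the Levi factor, and the remaining generators $E_k^{(n)}$ kill $L$ and commute with the $F_j$ of the Levi factor. For $M\in\cY_P$ put
\[
\theta_L:\ M\xrightarrow{\mathrm{coev}}L^*\ot L\ot M\xrightarrow{1\ot c_{L,M}}L^*\ot M\ot L\xrightarrow{a_L}M.
\]
This is natural in $M$. On $[Y]_P$ it equals $\langle L,c_{L,Y}\rangle$, by the coend relation for $c_{L,Z}$ and the hexagon axiom. Every object is a quotient of some $[Y]_P$, so $\theta_L$ is always a morphism in $\cY_P$.

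It is additive in $L$ by \eqref{trace}, and multiplicative by the other hexagon axiom. So the character ring $R_P$ of the Levi factor acts on $\cY_P$. In particular $R$ acts on $\cY_B$, with $e^\eta=\theta_{\C_\eta}$.

Restriction of $Z$ gives a $B$-map $[Y]_P\to[Y]_B$. For $M\in\cY_B$, adjunction gives $\Ind^PM$ a unique $\cY_P$-structure for which the counit $\Ind^PM\to M$ respects the $a_Z$, $Z\in\rep P$. Both of these $B$-maps are $R_P$-linear. This follows as in \eqref{trace}, because $c_{L,M}$ preserves a $B$-stable flag of $L$ and has diagonal entries $c_{\C_\eta,M}$.

\paragraph{Specialization.}
For $t\in T$, let $\cY_{P,t}\subset\cY_P$ be the full subcategory on which $R_P$ acts by evaluation at $t$. It depends only on the orbit $W_Pt$. Its forgetful functor has the left adjoint
\[
[Y]_{P,t}=[Y]_P\ot_{R_P}\C_t.
\]
For $P=B$ we write $\cY_t$ and $[Y]_t$. There is a decomposition
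\begin{equation}\label{OB}
\cO(B)=\bigoplus_{\eta\in\Lambda}\bigoplus_{\gamma\ge0}(\dot U^+_\gamma)^*,
\end{equation}
in which $\xi\ot z$ is the functional $x\mapsto\xi(xz)$ in the summand $\eta=\wt z$. Up to nonzero scalars, $e^\mu$ shifts $\eta$ by $\mu$. Hence $[Y]_B$ is free over $R$, the functor $[-]_t$ is exact, and all weights of $[\C_\nu]_t$ are $\le\nu$. In \S6 we will see that $[\C]_t$ is a Verma module.

\section{Cohomology}

\begin{theorem}\label{B}
Let $Q$ be $G$ or some $P_i$, and let $Y\in\rep Q$ and $t\in T$. The natural maps
\[
R\ot_{R_Q}[Y]_Q\to R\Ind^Q[Y]_B,\qquad [Y]_{Q,t}\to R\Ind^Q[Y]_t
\]
are isomorphisms.
\end{theorem}

Fix $X=St\ot X'$ with $X'\in\rep Q$, and let $B\subset P\subset Q$. For $M\in\Rep P$, facts (S2) and (S3) give
\begin{equation}\label{cd}
\Ext_P^k(X,M)=\Ext^k_B(X,M)=\Hom_G\bigl(St,R^k\Ind^G(M\ot X'^*)\bigr)=0\qquad(k>N).
\end{equation}

Let $\cI_P$ be the dg category of bounded below complexes of injective $P$-modules, of countable dimension, with finite-dimensional total cohomology. It is a model for $D^b(\rep P)$. Consider the bimodule
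\[
\mathcal M(Z,Z')=\Hom^\bullet_P(Z\ot X,\,Y\ot Z').
\]
Let $H_P=HH_\bullet(\cI_P,\mathcal M)$ be the homology of the Hochschild complex
\[
\bigoplus_{n\ge0}\ \bigoplus_{Z_0,\dots,Z_n}\mathcal M(Z_0,Z_n)\ot\cI_P(Z_n,Z_{n-1})\ot\cdots\ot\cI_P(Z_1,Z_0)[n].
\]

A \emph{compatible functor} is a dg functor $\Phi:\cI_P\to\cI_{P'}$ with natural isomorphisms $\Phi(Z\ot X)\cong\Phi Z\ot X$ and $\Phi(Y\ot Z)\cong Y\ot\Phi Z$. It induces $\Phi_*:H_P\to H_{P'}$, and $(\Phi\Psi)_*=\Phi_*\Psi_*$. Morphisms of compatible functors are closed of degree $0$ and respect these isomorphisms.

Let $I(Z)$ be the cobar injective resolution of $Z$, obtained by repeatedly inducing from the trivial group. It commutes with filtered colimits and, by the tensor identity, with tensoring on either side. We use three compatible functors:
\begin{itemize}
\item $\Ind^P$, which induces $\ind:H_B\to H_P$;
\item $I\circ\mathrm{Res}$, which induces $\res:H_P\to H_B$;
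\item $-\ot\C_\eta$ on $\cI_B$, made compatible by $c_{\C_\eta,X}$.
\end{itemize}
Units and counits of adjunction respect the tensor identity. So they give morphisms of compatible functors, after inserting $Z\to I(Z)$ where needed.

We also use the following standard criterion. Let $\iota:\cK\to\cI$ be a dg functor such that
\begin{equation}\label{crit}
\cI(\iota-,Z')\ot^L_\cK\cI(Z,\iota-)\to\cI(Z,Z')\quad\text{is a quasi-isomorphism}
\end{equation}
for all $Z,Z'$ in a set generating $\cI$ under shifts and cones. Then $HH(\cK,\mathcal M)\cong HH(\cI,\mathcal M)$ for every $\cI$-bimodule $\mathcal M$. Indeed, \eqref{crit} is this assertion for representable bimodules, and these resolve all others. The criterion applies, for example, to a generating full subcategory.

\begin{lemma}[Additivity, cf.\ \cite{Ke}]\label{add}
If $\Phi$ has acyclic values, then $\Phi_*=0$. For a morphism $u:\Phi\to\Psi$ we have $\mathrm{Cone}(u)_*=\Psi_*-\Phi_*$. In particular, quasi-isomorphic compatible functors induce the same map.
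\end{lemma}

\begin{proof}
Acyclic objects are contractible, so the Hochschild complex of the full subcategory they form is acyclic. This gives the first claim. It remains to prove additivity on short exact sequences of functors. Applied to the cone of the identity, this gives $\Phi[1]_*=-\Phi_*$, and the second claim follows.

Consider the dg category of pairs $Z'\subset Z$ in $\cI_{P'}$, where morphisms and bimodule elements must preserve the subcomplexes. We need $\mathrm{tot}_*=\mathrm{sub}_*+\mathrm{quot}_*$ for its three functors to $\cI_{P'}$. By \eqref{crit} we may restrict to objects of the two kinds $(Z\subset Z)$ and $(0\subset Z)$, which generate. No nonzero morphism or bimodule element goes from the first kind to the second. So a nonzero cyclic string involves only one kind, and on such strings the identity is clear.
\end{proof}

\begin{lemma}\label{comp}
We have $H_P\cong\Ext_P^\bullet(X,[Y]_P)$. Under these isomorphisms, $\res$ is induced by $[Y]_P\to[Y]_B$, and $(-\ot\C_\eta)_*$ is induced by $e^\eta$.
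\end{lemma}

\begin{proof}
Regard $\cK=\rep P$ as an ordinary linear category. Let $Z'$ be a complex of $P$-modules. Then $\Hom_P(-,Z')$ is the filtered union of the $\Hom_P(-,Z'')$ over finite-dimensional subcomplexes $Z''\subset Z'$. By Yoneda's lemma, for any linear functor $F$ from $\cK$ to complexes,
\[
\Hom_P(-,Z')\ot^L_\cK F=\varinjlim F(Z'').
\]

First take $Z'\in\cI_P$ and $F=\Hom_P(Z,I(-))$ with $Z\in\cK$. This verifies \eqref{crit} for $I:\cK\to\cI_P$. Now $\mathcal M(IZ,IZ')\simeq\Hom_P(X,I(Z^*\ot Y\ot Z'))$ for $Z,Z'\in\cK$. So $H_P$ is the cohomology of the direct sum total complex of $\Hom_P(X,I(\mathrm{Bar}_\bullet))$, where
\[
\mathrm{Bar}_n=\bigoplus(Z_0^*\ot Y\ot Z_n)\ot\cK(Z_n,Z_{n-1})\ot\cdots\ot\cK(Z_1,Z_0).
\]

Next take $F$ to be the forgetful functor and $Z'=\cO(P)$, so that $\Hom_P(Z,Z')=Z^*$. This shows that $\mathrm{Bar}_\bullet$ resolves $[Y]_P$. By \eqref{cd}, its truncation at bar degree $n$ computes $\Ext^k_P(X,[Y]_P)$ for $k>N-n$. Letting $n\to\infty$ gives the isomorphism.

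The construction is natural for the exact functors $\mathrm{Res}$ and $-\ot\C_\eta$. On coends the first induces $[Y]_P\to[Y]_B$. The second induces
\[
Z^*\ot Y\ot Z\to\C_\eta^*\ot(Z^*\ot Y\ot Z)\ot\C_\eta,
\]
by coevaluation followed by $c_{\C_\eta,-}$. This is the definition of $e^\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Lemma~\ref{comp}, $H_P$ is an $R_P$-module and $\res$ is $R_P$-linear. Since $R\Ind^P\C=\C$, we have $\ind\circ\res=1$. So $d_P=\res\circ\ind$ is an idempotent on $H_B$ with image $H_P$. Put $d_i=d_{P_i}$.

\emph{Rank one.} Let $P_i\subset Q$ and $\omega=\omega_i$. Since $R\Ind^{P_i}\C_\omega=0$, we have $d_ie^\omega d_i=0$.

The modules $Z$ and $Z\ot\C_\omega$, for $Z\in\rep P_i$, generate $D^b(\rep B)$. Indeed, they include the characters with $\langle\eta,\alpha_i^\vee\rangle\in\{0,1\}$, and tensoring with two-dimensional Levi modules produces the others.

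Let $C$ be the cone of the counit $D_i\to\mathrm{id}$. The functor $Z\mapsto C(C(Z)\ot\C_{-\omega})$ kills both kinds of generators, so it has acyclic values. By Lemma~\ref{add}, $(1-d_i)e^{-\omega}(1-d_i)=0$. Equivalently,
\[
1=d_i+e^\omega d_ie^{-\omega}(1-d_i).
\]
Hence $H_B=H_{P_i}\oplus e^\omega H_{P_i}$. Also $R=R_{P_i}\oplus e^\omega R_{P_i}$, and $\partial_i$ is the first projection. Therefore
\begin{equation}\label{rk1}
H_B=R\ot_{R_{P_i}}H_{P_i},\qquad d_i=\partial_i\ot1.
\end{equation}

\emph{The case $Q=G$.} By \eqref{rk1}, for $f\in R$ we have
\[
d_if=(s_if)\,d_i+\frac{f-s_if}{1-e^{\alpha_i}}.
\]
By Lemmas~\ref{BS} and~\ref{add}, the idempotents $d_i$ satisfy the braid relations, and their product along a reduced word for $w_G$ is $d_G$.

The abstract algebra generated by $R$ and the $d_i$ with these relations is spanned over $R$ by elements $d_w$, $w\in W$. By (S1) it is therefore the matrix algebra $\End_{R^W}(R)$. In it, $\partial_{w_G}$ is a projection onto $R^W\cdot1$. Morita equivalence gives
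\[
H_B=R\ot_{R^W}d_GH_B=R\ot_{R^W}H_G.
\]

\emph{Conclusion.} In both cases the first map of the theorem becomes an isomorphism under $\Ext_Q^\bullet(St\ot X',-)$, for every $X'$. Every object of $\rep Q$ is a quotient of some $St\ot X'$. So these functors would detect the lowest nonzero cohomology of the cone, and the cone is zero.

Resolve $[Y]_t$ by the Koszul complex of $t$ on the free $R$-module $[Y]_B$. The first isomorphism then gives $R\Ind^Q[Y]_t=\C_t\ot^L_{R_Q}[Y]_Q$. The left side lies in degrees $\ge0$ and the right side in degrees $\le0$. So both equal $[Y]_{Q,t}$.
\end{proof}

\section{Generation}

\begin{theorem}\label{C}
If $t$ is regular, every $[Z]_t$ with $Z\in\rep B$ lies in the thick subcategory of $D^b(\cY_t)$ generated by the $[V]_t$ with $V\in\rep G$.
\end{theorem}

\begin{proof}
\emph{Step 1: intertwining functors.} By Theorem~\ref{B}, $[-]_{P_i,t}$ is exact, as is $[-]_t$. So the forgetful functors preserve injectives, and for $Y\in\rep P_i$ and $M\in D^b(\cY_t)$,
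\[
R\Hom([Y]_t,M)=R\Hom_B(Y,M)=R\Hom([Y]_{P_i,t},R\Ind^{P_i}M).
\]
Let $\mathcal S_{i,t}$ be the thick subcategory generated by these $[Y]_t$. Since $R\Ind^{P_i}[Y]_t=[Y]_{P_i,t}$, the functor $R\Ind^{P_i}$ is fully faithful on $\mathcal S_{i,t}$. As idempotents split, its image is the thick subcategory of $D^b(\cY_{P_i,t})$ generated by the $[Y]_{P_i,t}$. This image is the same for $t$ and $s_it$. We obtain an equivalence
\[
T_i:\mathcal S_{i,t}\to\mathcal S_{i,s_it},\qquad T_i[Y]_t=[Y]_{s_it}.
\]
It preserves the morphisms $\langle Z,\phi\rangle$ defined over $P_i$.

Write $m_t(\nu)=[\C_\nu]_t$. It suffices to treat these objects. We use induction on $d=|\nu|$, for all regular $t$ at once. Let $\mathcal N_t$ be the thick subcategory generated by the $m_t(\xi)$ with $|\xi|<d$. The inductive hypothesis is that $\mathcal N_t$ is generated by the $[V]_t$, where $V\in\rep G$ has all weights of length $<d$. Thus $\mathcal N_t\subset\mathcal S_{i,t}$ and $T_i\mathcal N_t=\mathcal N_{s_it}$. Put $\mathcal Q_t=D^b(\cY_t)/\mathcal N_t$.

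\emph{Step 2: if $|\nu|=d$, then $m_t(\nu)\in\mathcal S_{i,t}$, and $T_im_t(\nu)\cong m_{s_it}(s_i\nu)$ in $\mathcal Q_{s_it}$.}

Write $s=s_i$, $\omega=\omega_i$ and $n=\langle\nu,\alpha_i^\vee\rangle$. If $n=0$, then $\C_\nu$ is a $P_i$-module and we are done. Otherwise we treat $\nu$ and $s\nu$ together and assume $n>0$.

Let $L$ be the Levi module with basis $v_+,v_-$ of weights $\omega,s\omega$, and put $Y=\C_{\nu-n\omega}\ot L^{\ot n}$. There are $B$-maps $a:\C_\nu\to Y$ and $b:Y\to\C_{s\nu}$, and all other weights of $Y$ have length $<d$. So
\[
m_t(\nu)\xrightarrow{a}[Y]_t\xrightarrow{b}m_t(s\nu)
\]
extends to a triangle in $\mathcal Q_t$.

Let $\phi:L\ot Y\to Y\ot L$ be the $P_i$-map that moves the character $\C_{\nu-n\omega}$ to the front and is the identity on $L^{\ot(n+1)}$. Put $r=\langle L,\phi\rangle$.

The map $\phi(1\ot a)$ has image in $Y\ot v_+$. By \eqref{trace}, only $\C v_+$ contributes to $ra$, and $ra=a\,\langle\C_\omega,\mathrm{flip}\rangle$. Likewise $(b\ot1)\phi$ kills $v_+\ot Y$, so $br=\langle\C_{s\omega},\mathrm{flip}\rangle\,b$. Since $c_{\C_\eta,\C_\xi}=q^{-(\eta,\xi)}\mathrm{flip}$, we get
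\[
ra=\kappa_+a,\qquad br=\kappa_-b,\qquad\text{where }\ \kappa_+=q^{(\omega,\nu)}t(\omega),\quad\kappa_-=q^{(\omega,\nu)}t(s\omega).
\]
By regularity, $\kappa_+/\kappa_-=t(\alpha_i)\ne1$. The map $\epsilon=(r-\kappa_-)/(\kappa_+-\kappa_-)$ takes $[Y]_t$ into $\ker b$ and is the identity on $m_t(\nu)$. The inclusion $m_t(\nu)\subset\ker b$ is invertible in $\mathcal Q_t$. So in $\mathcal Q_t$,
\[
[Y]_t=m_t(\nu)\oplus m_t(s\nu),
\]
and $r$ acts on the two summands by $\kappa_+$ and $\kappa_-$. Replacing $t$ by $st$ exchanges these eigenvalues, while $T_i$ preserves $r$. This proves Step~2.

\emph{Step 3: orthogonality.} Let $\nu\ne\nu'$ have length $d$. We claim that
\[
\Hom^\bullet_{\mathcal Q_t}(m_t(\nu),m_t(\nu'))=0.
\]
By Step~2 we may apply any $w\in W$ to the triple $(t,\nu,\nu')$. So assume $\nu$ is dominant. By \eqref{ext},
\[
R\Hom(m_t(\nu),m_t(\xi))=R\Hom_B(\C_\nu,m_t(\xi))=0\qquad(\xi\ne\nu,\ |\xi|\le d).
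\]
Thus $m_t(\nu)$ is left orthogonal to $\mathcal N_t$, so morphisms out of it are unchanged in the quotient. Taking $\xi=\nu'$ proves the claim.

Finally, let $V=\Ind^G\C_\eta$ with $\eta\in W\nu$ antidominant. In $\mathcal Q_t$, the object $[V]_t$ is an iterated extension of the $m_t(\xi)$, $\xi\in W\nu$, each occurring once. By the claim it is their direct sum. So $m_t(\nu)$ lies in the thick subcategory generated by $[V]_t$ and $\mathcal N_t$. This completes the induction.
\end{proof}

\section{Proof of Theorem~\ref{A}}

\subsection{Verma modules}

Put $t=t_\lambda$. Define $\mathcal H_\lambda$ like $\cA_\lambda$, with $U$ in place of $\cD$. Let $U^{hb}=U^-U^0\dot U^+$ be the hybrid quantum group \cite{Ga}. It is the specialization of the $\mathbb A$-subalgebra of the generic quantum group with this triangular decomposition.

On $M\in\mathcal H_\lambda$, let $x\in U^0\dot U^+$ act by $\lambda(x_2)\beta(x_1)$. This agrees with the given action of $U(\mathfrak b)$. Equivariance becomes the rule $xu=\ad(x_1)(u)\,x_2$, by which one multiplies in $U^{hb}$. So $\mathcal H_\lambda$ consists of the $\Lambda$-graded, $\dot U^+$-locally finite $U^{hb}$-modules on which $K_\mu$ acts in degree $\nu$ by $\lambda(K_\mu)q^{(\mu,\nu)}$.

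The forgetful functors $\cA_\lambda\to\mathcal H_\lambda\to\Rep B$ have exact left adjoints
\[
M\mapsto\cO\ot M,\qquad Z\mapsto U^{hb}\ot_{U^0\dot U^+}(Z\ot\C_\lambda).
\]
These send $\C$ to $M_\lambda$ and $M_\lambda$ to $\cD^\lambda$. Hence $R\Gamma=R\Hom_B(\C,-)$ on the Grothendieck category $\cA_\lambda$.

\begin{lemma}\label{verma}
Each $M\in\mathcal H_\lambda$ is naturally an object of $\cY_t$, with the same underlying $B$-module. The map $[\C]_t\to M_\lambda$ given by the highest weight vector $v_\lambda$ is an isomorphism.
\end{lemma}

\begin{proof}
Formula \eqref{braid} defines $c_{Z,M}$ for $Z\in\rep B$. It is $\dot U^+$-linear and multiplicative in $Z$, because the identities in (S4) that express this hold over the $\mathbb A$-form of $U^{hb}$.

Let $\lambda$ act on $Z$ by $z\mapsto\lambda(K_{\wt z})z$. On $Z\ot M$, the action of $\dot U^+$ through $U^{hb}$ is the tensor product $B$-action. On $M\ot Z$ it is the conjugate of the tensor product $B$-action by $1\ot\lambda$. So $\sigma_Z=(1\ot\lambda^{-1})c_{Z,M}$ is a $B$-map, and
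\[
a_Z=(1\ot\mathrm{ev})(\sigma_{Z^*}\ot1)
\]
makes $M$ an object of $\cY_B$. In degree $\nu$, the three maps defining $e^\eta$ contribute
\[
q^{(2\rho,\eta)}\cdot q^{-(\eta,\nu)}\cdot\lambda(K_\eta)^2q^{(\eta,\nu)}=t(\eta).
\]

For weight vectors $\xi,z$, the element $a_Z(\xi\ot v_\lambda\ot z)$ is a nonzero multiple of $\sum_b\xi(S(x_b)z)\,y_bv_\lambda$, with $x_b,y_b$ as in (S4). So each summand $(\dot U_\gamma^+)^*$ of \eqref{OB} maps isomorphically onto $U^-_{-\gamma}v_\lambda$.
\end{proof}

\subsection{Global sections}

For $Z\in\rep G$ and any $U$-module $M$, put $c_{M,Z}(m\ot z)=\Theta(z\ot K_{-\wt z}m)$. Define the Drinfeld map $j:[\C]_G\to U$ by
\[
j(\xi\ot z)\,m=(1\ot\mathrm{ev})(c_{Z^*,M}\ot1)(1\ot c_{M,Z}^{-1})(\xi\ot z\ot m).
\]
By (S4) it is defined over $\mathbb A$ and is ad-equivariant. Generically, let $Z$ be simple, $z$ a lowest weight vector of weight $-\mu$, and $\xi$ the dual vector. Then $\xi\ot z$ generates $Z^*\ot Z$, and $j(\xi\ot z)=K_{-2\mu}$. By (S5), the generic image of $j$ is the ad-finite part.

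We have $c^{-1}_{M_\lambda,Z}(z\ot v_\lambda)=v_\lambda\ot\lambda z$, so
\[
j(\xi\ot z)v_\lambda=a_Z(\xi\ot v_\lambda\ot z).
\]
Thus $x\mapsto j(x)v_\lambda$ is the composite $[\C]_G\to[\C]_t\cong M_\lambda$. As $\lambda$ varies, $t$ runs through all of $T$.

A $G$-submodule of $[\C]_G$ that maps to zero in every $[\C]_t$ maps to zero in the free $R$-module $[\C]_B$. By Theorem~\ref{B} it is then zero. We use this twice.

First, $j$ is injective at $q$. So $j(\cO_{\mathbb A})$ is saturated in $U_{\mathbb A}$, and hence equals the ad-finite part of $U_{\mathbb A}$. Thus $j:[\C]_G\cong U^{fin}$.

Second, for $f\in R^W$ the $G$-map $x\mapsto fx-j^{-1}(z_fj(x))$ vanishes. So $j$ induces $[\C]_{G,t}\cong U^\lambda$.

For any $B$-module $M$ we have $R\Ind^GM=R\Hom_B(\C,\cO\ot M)$. Theorem~\ref{B} and Lemma~\ref{verma} therefore give
\[
U^\lambda\xrightarrow{\ \sim\ }R\Ind^GM_\lambda=R\Gamma(\cD^\lambda).
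\]
This is the natural map, adjoint to $u\mapsto uv_\lambda$.

To see that it is a ring map, let $\tilde u\in\cO\ot U^{fin}\subset\cD$ be the $G$-invariant element with $(\varepsilon\ot1)\tilde u=u$. Then $u$ acts on $\cD^\lambda$ as right multiplication by $\tilde u$. Invariants commute with $U$, so $(\varepsilon\ot1)(\tilde u'\tilde u)=uu'$. This proves the first part of Theorem~\ref{A}.

\subsection{The equivalence}

Let $M\in\cA_\lambda$. As a $B$-module, $M$ is a summand of $\cO\ot M$. So $R^k\Gamma(M)=0$ for $k>N$. Hence $R\Gamma$ extends to unbounded complexes, has amplitude $[0,N]$, and can be computed on any complex of $\Gamma$-acyclic objects.

For $V\in\rep G$ with coaction $v\mapsto v_0\ot v_1$, the map $v\ot m\mapsto v_0\ot v_1m$ is a natural $B$-isomorphism $V\ot M\cong M^{\oplus\dim V}$. So for $Z\in\rep B$ and $M\in D^+(\cA_\lambda)$,
\begin{equation}\label{triv}
\Ext_B^n(V\ot Z,M)\cong\Ext_B^n(Z,M)^{\oplus\dim V}.
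\end{equation}

\begin{lemma}\label{bound}
Let $\lambda$ be regular. There is a constant $c$ such that, for every complex $M$ in $\cA_\lambda$ and every $n$, if $R^k\Gamma(M)=0$ for all $|k-n|\le c$, then $H^n(M)=0$.
\end{lemma}

\begin{proof}
Since $R\Gamma$ has finite amplitude, we may truncate and assume $M$ is bounded below.

By Lemma~\ref{verma}, $\Ext^n_B(Z,M)=\Hom_{D^+(\cY_t)}([Z]_t,M[n])$ for $Z\in\rep B$. We claim there is a constant $c(Z)$ such that this group vanishes whenever $R^k\Gamma(M)=0$ for $|k-n|\le c(Z)$. For $G$-modules, $c(Z)=0$ works by \eqref{triv}. The existence of such a constant passes to shifts, cones and summands in $D^b(\cY_t)$. So the claim follows from Theorem~\ref{C}.

Let $V_0$ be the classical simple module of highest weight $2\rho$, and $V_1$ its quotient by the highest weight line. For each $k\ge0$ we have the exact Koszul complex
\[
0\to\C_{2k\rho}\to S^kV_0\to S^{k-1}V_0\ot V_1\to S^{k-2}V_0\ot{\textstyle\bigwedge^2}V_1\to\cdots.
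\]
Its length is bounded independently of $k$, and only finitely many modules $\bigwedge^pV_1$ occur. Pull it back by Frobenius and use \eqref{triv}. We find that a single constant $c$ works for all the modules $V\ot\C_{2k\ell\rho}$.

By \eqref{ample}, every $n$-cocycle of $M$ lies in the image of a $B$-map from some $V\ot\C_{2k\ell\rho}$ to the module of $n$-cocycles. Under our hypothesis the resulting morphism to $M[n]$ is zero in the derived category. So the cocycle is a coboundary.
\end{proof}

Now let $\lambda$ be regular. Let $\mathcal L:D^-(U^\lambda\text{-}\mathrm{mod})\to D^-(\cA_\lambda)$ be the left adjoint of $R\Gamma$. It replaces each copy of $U^\lambda$ in a free resolution by $\cD^\lambda$.

The functors $R^k\Gamma=\Ext^k_B(\C,-)$ commute with direct sums, and $R\Gamma(\cD^\lambda)=U^\lambda$. So the unit $\mathrm{id}\to R\Gamma\circ\mathcal L$ is an isomorphism. Hence $R\Gamma$ kills the cone of the counit, and that cone is zero by Lemma~\ref{bound}.

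Finally, if $F$ is bounded then so is $R\Gamma(\mathcal LF)\cong F$, and $\mathcal LF$ is bounded by Lemma~\ref{bound}. So $R\Gamma$ and $\mathcal L$ are inverse equivalences of the bounded derived categories. \qed

\end{document}
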